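\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\fB}{\mathfrak B}
\newcommand{\tM}{\tilde M}
\newcommand{\ess}{\sigma_{\mathrm{ess}}}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Infinitely many spectral gaps]{Complete manifolds with bounded curvature and infinitely many spectral gaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
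We show that every closed surface has a smooth metric whose lift to each noncompact covering has infinitely many gaps in its essential spectrum, tending to infinity. In particular, the Bethe--Sommerfeld property fails for smooth periodic metrics on the plane. In every dimension $n\ge2$ the same conclusion holds for a generic metric which is H\"older continuous with all exponents below $1/2$. Also, on any complete noncompact manifold with bounded curvature and positive injectivity radius, we prescribe the essential spectrum in an arbitrary compact interval of positive numbers by a uniformly equivalent metric of the same kind.
\end{abstract}
\maketitle
\tableofcontents

\section{\textbf{Introduction}}

Let $\Delta\ge0$ be the Laplacian of a complete Riemannian manifold, acting on $L^2$. Its essential spectrum $\ess$ is what remains of the spectrum when the isolated eigenvalues of finite multiplicity are removed. All our manifolds are connected and have dimension $n\geq2$. Coverings need not be regular.

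\begin{definition}
A gap is a bounded component of $\R\setminus\ess$. We say that there are \emph{gaps tending to infinity} if $\ess$ and $[0,\infty)\setminus\ess$ are both unbounded.
\end{definition}

There are no gaps if the Ricci curvature is asymptotically nonnegative \cite{LZ}. Following work of Post \cite{Po}, Lled\'o and Post \cite{LP} and Khrabustovskyi \cite{Kh}, Schoen and Tran \cite{ST} obtained any finite number of gaps in two general settings. The first is an arbitrary noncompact covering of a compact manifold. The second is an arbitrary uniform equivalence class of complete noncompact manifolds with bounded curvature and positive injectivity radius. Their metrics degenerate as the number of gaps grows. Lott \cite{Lo} had found infinitely many gaps on a surface of finite area, whose injectivity radius is zero.

For smooth periodic Schr\"odinger operators on $\R^n$, $n\ge2$, the number of gaps is finite. This is the Bethe--Sommerfeld conjecture, proved by Parnovski \cite{Pa}. Schoen and Tran asked whether it has a Riemannian analogue. Vorobets \cite{Vo} proved finiteness for planar operators $\epsilon^{-1}\Delta$ with separable coefficient. Very recently Ammari, Gao and Qiu \cite{AGQ} obtained gaps tending to infinity for planar periodic divergence form operators with bounded measurable coefficients. They proposed that continuity should rule this out.

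\begin{conjecture}[\cite{AGQ}]\label{conj}
If $A$ is a continuous, real symmetric, positive definite, $\Z^2$-periodic matrix field, then the spectrum of $-\operatorname{div}(A\nabla)$ on $\R^2$ contains a half-line.
\end{conjecture}

Similarly, Mari, Ranieri, Sampaio and Vit\'orio \cite[Questions 1 and 2]{MRSV} asked whether the spectrum contains a half-line when the Ricci curvature is bounded below and either the volume is infinite or the bottom of the spectrum is positive. Our first theorem answers all of these questions negatively.

\begin{theorem}\label{surface}
Every closed surface $M$ has a smooth metric whose lift to each noncompact covering of $M$ has gaps tending to infinity.
\end{theorem}

\begin{corollary}\label{cor}
\begin{enumerate}
\item Conjecture \ref{conj} fails for some $A$ of class $C^\infty$.
\item There is a smooth positive function $\epsilon$ on $\R^2$, periodic under a lattice, such that $\epsilon^{-1}\Delta$ has gaps tending to infinity.
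\item There is a complete surface with bounded curvature, positive injectivity radius and positive bottom of the spectrum, whose spectrum contains no half-line.
\end{enumerate}
\end{corollary}

In higher dimensions we treat all coverings at the price of lower regularity, and special coverings with analytic metrics. Let $\mathcal R(M)$ be the space of metrics which are $C^\alpha$ for every $\alpha<1/2$, with the topology given by all these norms. The Laplacian of such a metric is defined by its quadratic form.

\begin{theorem}\label{holder}
\begin{enumerate}
\item Let $M$ be any closed manifold. For every metric in a dense $G_\delta$ subset of $\mathcal R(M)$, each noncompact covering of $M$ has gaps tending to infinity.
\item For every $n\ge3$ there is a closed real analytic Riemannian $n$-manifold with an infinite cyclic covering which has gaps tending to infinity.
\end{enumerate}
\end{theorem}

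In the second setting of \cite{ST} we obtain infinitely many gaps with no additional hypothesis. It suffices to let $K$ be a Cantor set in the next theorem.

\begin{theorem}\label{prescribe}
Let $(M,g_0)$ be complete and noncompact, with bounded curvature and positive injectivity radius. Let $0<a<b$ and let $K\subset[a,b]$ be closed. There is a smooth metric $g$, conformal and uniformly equivalent to $g_0$, with bounded curvature and positive injectivity radius, such that $\ess(M,g)\cap[a,b]=K$.
\end{theorem}

Two questions remain open. We do not know whether Theorem \ref{surface} holds with a smooth metric for every closed manifold of dimension $n\ge3$; our proof uses Lemma \ref{sphere}(1), which is special to dimension two. Nor do we know whether the gaps in Theorem \ref{prescribe} can always be made to tend to infinity.

We outline the proof of Theorem \ref{surface}. At frequency $k$, the number of waves passing between adjacent fundamental domains is of order $k$. If almost no closed geodesic is homotopically nontrivial, Rokhlin's lemma shows that it is enough to stop $o(k)$ of them. Thus the operator becomes invertible after $o(k)$ auxiliary variables are adjoined in each fundamental domain. We then find these variables inside the surface. A thin band of curvature one about a suitable closed geodesic carries $ck$ approximate eigenfunctions with a common eigenvalue. Since they are in resonance, a perturbation of size $k^{-N}$ can couple them to the other waves with full strength. A Baire argument completes the proof.

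The use of resonators to open gaps is familiar for graphs \cite{SA}, and the auxiliary variables form a Grushin problem in the sense of \cite{SZ}. Theorem \ref{holder}(1) separates cells by reflecting walls, as in \cite{AGQ}. Our walls have small amplitude; they are made by concatenating periodic potentials with different gaps and separating variables, as in \cite{Av,DFG}. Theorem \ref{holder}(2) modifies the Sol-manifolds studied in \cite{BDV}. Theorem \ref{prescribe} combines the spherical bubbles of \cite{ST} with sparse defects in the manner of \cite{Kl}.

Section 2 contains definitions and facts about the round sphere. Section 3 introduces our class of metrics on surfaces, and Section 4 the approximate eigenspace. The two steps above are carried out in Sections 5 and 6. Sections 7 and 8 give the constructions for Theorems \ref{holder} and \ref{prescribe}. The proofs are completed in Section 9.

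\section{\textbf{Definitions and Preliminaries}}

\subsection{Definitions}
Functions are real unless we say otherwise. We write
\[
Q_\lambda(u,w)=\int\big(\langle du,dw\rangle-\lambda uw\big)\,dv,\qquad Q_\lambda(u)=Q_\lambda(u,u).
\]
The number $\lambda$ is outside the spectrum exactly when $Q_\lambda:H^1\to H^{-1}$ is invertible.

\begin{definition}
Let $g$ be a continuous metric on a closed manifold $M$. We call $\lambda$ a \emph{common gap point} if $Q_\lambda$ is invertible on every covering $\tM$, with a bound independent of $\tM$.
\end{definition}

For fixed $\lambda$ this condition is open under uniformly small changes of $g$, since these change $Q_\lambda$ by a form of small norm.

\begin{lemma}\label{unbounded}
If $g$ has arbitrarily large common gap points, then every noncompact covering has gaps tending to infinity.
\end{lemma}

\begin{proof}
We must show that $\ess(\tM)$ is unbounded. Fix $L>0$ and an evenly covered ball $B$. By Rellich's theorem there is $u\in C_c^\infty(B)$ with $\|u\|_{L^2}=1$ whose squared norm in $H^1(B)^*$ is at most $1/(3+3L)$. Its lifts form an infinite orthonormal set. Their spectral measures $m$ satisfy $\int(1+t)^{-1}dm\le 1/(3+3L)$ and have the same first moment. Hence $m([L,L'])\ge1/3$ for a fixed $L'$, and the spectral projection of $[L,L']$ has infinite rank.
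\end{proof}

Until the end of Section 6, $k$ is a large integer and
\[
\lambda=k(k+1),\qquad P=\Delta-\lambda,\qquad Q=Q_\lambda .
\]
An object depending on $k$ is \emph{tempered} if its norm is $O(k^C)$ for some $C$. It is \emph{negligible} if its norm is $O(k^{-N})$ for all $N$. For smooth functions we require this in each $C^s$ norm. The sign $\equiv$ means equality up to a negligible error.

A tempered symmetric form on a Hilbert space is \emph{regular} if it has a tempered inverse. Regularity is preserved by errors $O(k^{-A})$ with $A$ large enough, by tempered changes of variables with tempered inverse, and by taking the Schur complement of a regular block. If a tempered map $\beta$ has a tempered right inverse, then $q(u)+2\langle c,\beta u\rangle$ is regular if and only if $q$ is regular on $\ker\beta$. We then call $c$ a \emph{multiplier}.

\subsection{Preliminaries}
We use the semiclassical wave front set $\WF$ with $h=1/k$. Our functions usually depend linearly on a vector in a Euclidean space of dimension $O(k)$, and all statements are uniform on its unit ball. Put
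\[
\Lambda=\sqrt{\Delta+1/4}-1/2,\qquad W(t)=e^{-it(\Lambda-k)},
\]
so that $P=(\Lambda-k)(\Lambda+k+1)$. We need the following standard facts; see \cite{Zw} and \cite[Appendix E]{DZ}.

\begin{itemize}
\item[(M1)] A tempered $f\in H^{-1}$ with compact support can be written $f\equiv f'+Pv$. Here $v\in H^1$ and $f'\in C^\infty$ are tempered and supported near the support of $f$, and $\WF f'$ lies in any given neighborhood of the unit cosphere bundle $S^*M$. If $\WF f$ misses $S^*M$ we may take $f'=0$.
\item[(M2)] Near $S^*M$, the operator $W(t)$ moves wave front sets by the geodesic flow. Also $f-W(t)f=i(\Lambda-k)\int_0^tW(t')f\,dt'$.
\item[(M3)] If $u$ is supported in a fixed compact set containing no complete geodesic, then $\|u\|_{L^2}\le Ck^{-1}\|Pu\|_{L^2}$ and $\|u\|_{H^1}\le k^C\|Pu\|_{H^{-1}}$.
\item[(M4)] Take a compact tube of geodesic segments in $S^*M$ starting transversally on a curve. Let $f$ be a function on the curve with $\WF f$ in the projection of the initial covectors. Then $Pb\equiv0$ has a tempered microlocal solution along the tube, with initial value $f$, depending linearly on $f$.
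\end{itemize}

Let $H_k$ be the space of spherical harmonics of degree $k$ on the unit sphere $\Sp^2$, and $\Pi$ the projection onto it. On $\Sp^2$ we have $W(2\pi)=1$, and $\Pi$ is the average of $W(t)$ over a period. The algebraic statement in part (1) below is known; compare \cite{CdV}.

\begin{lemma}\label{sphere}
\begin{enumerate}
\item For each symmetric operator $S$ on $H_k$ there is a unique $V_S\in\bigoplus_{j=0}^kH_{2j}$ with $\Pi V_S\Pi=S$. The map $S\mapsto V_S$ is tempered.
\item Let $\mathcal A,\mathcal B\subset S^*\Sp^2$ be disjoint closed sets, invariant under $\xi\mapsto-\xi$. Let $S=\sum_a(\psi_a\otimes\phi_a+\phi_a\otimes\psi_a)$ have $O(k)$ tempered terms, with $\WF\psi_a\subset\mathcal A$ and $\WF\phi_a\subset\mathcal B$. Then
\[
\WF V_S\subset\{(x,\xi+\xi'):(x,\xi)\in\mathcal A,\ (x,\xi')\in\mathcal B\}.
\]
If $\WF u\subset S^*\Sp^2\setminus\mathcal B$, then $\WF(V_Su)\cap S^*\Sp^2\subset\mathcal B$. This set is empty if $\WF u$ also misses $\mathcal A$.
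\item Let $f$ be tempered and compactly microlocalized, with $\Pi f\equiv0$. Then $f\equiv Pv$, where $v$ is tempered and $\WF v$ lies in the union of $\WF f$ and the orbits through $\WF f\cap S^*\Sp^2$. If $f$ is supported in a ball of radius $r<1/10$, we may instead take $v$ supported in the concentric ball of radius $2r$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The adjoint of $\Phi:V\mapsto\Pi V\Pi$ sends $S$ to the diagonal $S(x,x)$ of its kernel. So $\Phi^*\Phi$ has kernel $\Pi(x,y)^2$. By Adams' formula for the integral of three Legendre polynomials \cite{Ad}, its eigenvalue on $H_{2j}$, $0\le j\le k$, is
\[
\mu_j=\frac{(2k+1)^2}{4\pi(2k+2j+1)}\,\frac{a_j^2\,a_{k-j}}{a_{k+j}},
\qquad a_j=4^{-j}\binom{2j}{j}\asymp(j+1)^{-1/2}.
\]
Thus $1/\mu_j$ is tempered. The domain and the target of $\Phi$ both have dimension $(k+1)(2k+1)$, which proves (1).

(2) We have $V_S=2(\Phi^*\Phi)^{-1}\sum\psi_a\phi_a$. The sum has wave front set in the displayed set, which is compact in $\{0<|\xi|<2\}$. By Stirling's formula $1/\mu_j$ is a symbol in $j/k$ on compact subsets of $(0,1)$. Hence $(\Phi^*\Phi)^{-1}$ acts on the sum as a pseudodifferential operator, and the inclusion follows. A nonzero vector in the plane is a sum of two unit vectors in at most one way. So an identity $\zeta'=\zeta+\xi+\xi'$ between unit covectors forces $\{\zeta',-\zeta\}=\{\xi,\xi'\}$. This gives the last two assertions.

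(3) By (M1) assume that $\WF f$ is close to $S^*\Sp^2$. Since $\Lambda+k+1$ is elliptic there, it suffices to solve $(\Lambda-k)v\equiv f$. For the first assertion take $v=i\int_0^{2\pi}(1-t/2\pi)W(t)f\,dt$. For the second, note that
\[
v_0=i\int_0^\pi W(t)f\,dt\equiv-i\int_{-\pi}^0W(t)f\,dt
\]
satisfies $(\Lambda-k)v_0=f-W(\pi)f$. The two expressions show that $v_0$ is negligible away from the ball and its antipode, and $W(\pi)f$ is negligible away from the antipode. Now cut off $v_0$.
\end{proof}

\section{\textbf{A Class of Metrics on Surfaces}}

\begin{proposition}\label{net}
Every closed surface $M$ has a smooth metric $g_*$ and finitely many simple closed contractible geodesics $C_i$ with the following properties.
\begin{enumerate}
\item The $C_i$ cross at right angles. Their union $G$ is a connected graph with edges of length $2\pi$, which cuts $M$ into polygons, called \emph{cells}.
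\item The curvature is $1$ near $G$.
\item The geodesic segments contained in a closed cell have bounded length.
\end{enumerate}
\end{proposition}

\begin{proof}
Triangulate $M$, regard the triangles as equilateral of side $1$, and draw the circle of radius $3/5$ about each vertex. These curves cross in pairs and cut $M$ into polygons with at least three sides. Replace each polygon by the regular right-angled polygon of constant curvature with the same number of sides and side length $2\pi$. This is a spherical octant, a square, or a hyperbolic polygon, and it satisfies (3).

Near each corner, interpolate radially in polar coordinates to $dr^2+\sin^2r\,d\theta^2$. Then, in a much thinner collar of each side, interpolate in Fermi coordinates to $dt^2+\cos^2t\,ds^2$. The second step changes nothing near the corners. In each step the two metrics agree to first order at the corner or side, so the change can be made small in $C^1$. The sides remain geodesics, with the same lengths and angles. Property (3) persists, because geodesics of $C^1$-convergent metrics subconverge to geodesics. The polygons now glue smoothly.
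\end{proof}

Consider the Fr\'echet space of smooth functions vanishing to infinite order on $G$. Let $\mathcal U$ be a $C^2$-small open neighborhood of $0$ in it, such that (3) holds uniformly for $e^{2\varphi}g_*$, $\varphi\in\mathcal U$. There is then $L$ such that every geodesic segment of length $L$ crosses some $C_i$ transversally.

Suppose $\varphi=0$ within a small distance $\rho$ of $G$. The \emph{band} $B_i=\{\operatorname{dist}(\cdot,C_i)\le\rho\}$ has metric $dt^2+\cos^2t\,d\theta^2$, with $\theta\in\R/2\pi n_i\Z$ for an integer $n_i$. It covers the equatorial band of $\Sp^2$. For $\alpha\le\rho$ let $\cP_i(\alpha)\subset S^*M$ be the union of the orbits which stay within distance $\alpha$ of $C_i$, and put $\cP(\alpha)=\bigcup_i\cP_i(\alpha)$. These orbits are closed and contractible. The sets $\cP_i(\rho)$ are disjoint.

\begin{definition}
The metric $e^{2\varphi}g_*$, $\varphi\in\mathcal U$, is in the class $\mathcal M(\rho)$ if $\varphi=0$ on the bands and the closed orbits outside $\cP(\rho)$ form a null set.
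\end{definition}

\begin{lemma}\label{generic}
The functions $\varphi$ which give a metric in $\mathcal M(\rho)$ for some small $\rho$ are dense in $\mathcal U$.
\end{lemma}

\begin{proof}
Functions vanishing near $G$ are dense, so let $\varphi=0$ on $N=\bigcup B_i$. A geodesic contained in $N$ follows some edge through an angle greater than $\pi$, and therefore lies in $\cP(\rho)$. Choose a sequence $\chi_j$ dense in $C_c^\infty(M\setminus N)$. Consider $\varphi+\sum s_j\chi_j$, where the $s_j$ are independent and uniformly distributed in small, rapidly shrinking intervals. By Fubini's theorem it suffices to show the following: for a fixed initial point and direction, the geodesic is closed and leaves $N$ with probability zero.

Suppose this occurs for the parameter $s^0$, with least period $t^0$. For $s$ near $s^0$, let $D(s)\in\R^2$ be the displacement of the orbit when it returns to a cross section at a time near $t^0$. The derivative of $D$ in the direction $\chi$ is given by $(y,y')(t^0)$, where
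\[
y''+Ky=\partial_\nu\chi,\qquad y(0)=y'(0)=0 ,
\]
$K$ is the curvature and $\nu$ is the unit normal. Some point outside $N$ is visited only once in a period. For a suitable $\chi$ supported near it, the derivative is nonzero. So $\partial D/\partial s_j\ne0$ for some $j$, and $D$ vanishes only on a null set near $s^0$. Countably many neighborhoods of such pairs $(s^0,t^0)$ cover them all.
\end{proof}

From now until the end of Section 6 we fix a metric in $\mathcal M(\rho)$. The vertices of $G$ and the midpoints of its edges are called \emph{nodes}. They divide $G$ into \emph{arcs} of length $\pi$; let $a_0$ be their number. A \emph{crossing} is a unit covector based in the interior of an arc and transverse to it. Crossings carry the symplectic area, of total mass $4\pi a_0$. This measure is preserved by the map sending a crossing to the next one on its geodesic.

A \emph{tower} is a sequence of closed disks $U_0,\dots,U_p$ of crossings, $p\geq1$, each mapped onto the next, such that the geodesic segments between them avoid the nodes. It is \emph{closed} if $U_p=U_0$ and it consists of full periods of orbits in the interior of some $\cP_i(\rho)$. Indices are then taken modulo $p$. Otherwise it is \emph{open}. All the $U_j$ are called \emph{inner}, except the two ends of an open tower.

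\begin{lemma}\label{towers}
For each $\varepsilon>0$ there are finitely many towers, with all the sets $\pm U_j$ disjoint, such that:
\begin{enumerate}
\item the inner disks have total area at least $2\pi a_0-\varepsilon$;
\item for each $i$, the disks $U_0$ of the closed towers in $\cP_i(\rho)$ have total area at least $2\pi(1-\cos\rho)-\varepsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
The orbits in $\cP_i(\rho)$ with a given direction form a disk of area $2\pi(1-\cos\rho)$. Those which meet a node form a closed null set. We nearly exhaust the rest by small disjoint closed disks, and this gives the closed towers.

Outside $\cP(\rho)$ the map on crossings is aperiodic almost everywhere. Let $\eta>0$. By Rokhlin's lemma \cite{Ha}, some set of area less than $\eta$ meets the orbits of all these crossings except a set of area less than $\eta$. Enlarge it to an open set, approximate that from inside by finitely many disks, and add their negatives. We get a symmetric set $\Sigma$ with null boundary and the same two properties, with $C\eta$ in place of $\eta$. By recurrence, almost every orbit which meets $\Sigma$ does so infinitely often in both directions.

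Such orbits are cut by $\Sigma$ into finite runs of consecutive crossings outside $\Sigma$. The first and last crossings of runs have total area at most $2|\Sigma|$. Almost every run has a neighborhood consisting of runs through the same arcs. Reversal acts freely on runs, since no geodesic retraces itself. By Vitali's theorem we can nearly exhaust the runs, modulo reversal, by finitely many small disjoint closed disks. We discard the runs with one crossing and take $\eta$ small.
\end{proof}

\section{\textbf{The Approximate Eigenspace}}

For $\alpha<\rho$ consider the real span of the spherical harmonics of degree $k$ and order $m$ with $|m|\ge k\cos\alpha$. Their wave front sets lie on the great circles of inclination at most $\alpha$. Pull them back to $B_i$, cut them off near $\partial B_i$ by an even function of $t$, and call the resulting space $T_i(\alpha)$. Then
\begin{equation}\label{dimT}
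\dim T_i(\alpha)=2(1-\cos\alpha)k+O(1),
\end{equation}
and $\psi\in T_i(\alpha)$ satisfies $P\psi\equiv0$ and $\WF\psi\subset\cP_i(\alpha)$. Different bands give spaces which are orthogonal up to negligible errors.

A number $\rho_1\in(\rho/2,\rho)$ will be chosen in Section 5, and we write $T_i=T_i(\rho_1)$. The \emph{matrix} of a function $V$ on $M$ consists of two sets of data. For each $i$ we take the form $\int_{B_i}V\psi\psi'$ on $T_i$. For each vertex in $C_i\cap C_j$ we take the form $\int V\psi\psi'$ on $T_i\times T_j$, integrated over the component of $B_i\cap B_j$ at that vertex.

\begin{lemma}\label{program}
The map sending $V$ to its matrix has a tempered right inverse. Here arbitrary symmetric forms are allowed on the $T_i$, and arbitrary bilinear forms at the vertices.
\end{lemma}

\begin{proof}
It suffices to find a right inverse up to negligible errors. Place a neighborhood of a vertex in $\Sp^2$. Then $T_i$ and $T_j$ become almost orthogonal subspaces of $H_k$, and Lemma \ref{sphere}(1) gives an even function $V_S$ with any prescribed form on $T_i\times T_j$. The integrand $V_S\psi\psi'$ is even, and is negligible outside the two antipodal regions where the bands meet. So we may use $2V_S$, cut off to one of them.

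Having treated all vertices, we correct the form on each $T_i$. Let an edge of $C_i$ be given by $0\le\theta\le2\pi$. Take $\chi\in C_c^\infty(\pi/4,7\pi/4)$ with $\sum_l\chi(\theta+l\pi)=1$, and add $2\chi(\theta)V_S$, cut off near $\partial B_i$. By evenness this contributes the form given by $S$. Its support meets no other band.
\end{proof}

Let $\tM$ be a covering. Each $C_i$ is contractible, so its lifts are closed curves; we call them \emph{sites}. Let $T$ be the closed span of the lifts of all the $T_i$, and let $\cH\subset H^1(\tM)$ be its $L^2$-orthogonal complement.

\begin{definition}
A \emph{bordering} of size $r$ and range $R_0$ is a form
\[
\fB(u,c)=Q(u)+2\langle Fc,u\rangle+\langle Dc,c\rangle,\qquad u\in\cH,\quad c\in\ell^2(\mathrm{sites};\R^r),
\]
where $F:\ell^2\to H^{-1}$ and $D=D^*$ are tempered. We require that $F$ send the variables at a site to distributions supported within distance $R_0$ of it, and that $D$ couple only sites within distance $R_0$.
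\end{definition}

Such data are always defined on the universal covering, invariantly under deck transformations. They pass to any other covering by summation over the corresponding subgroup. Since supports have bounded size, all norms and errors are bounded independently of the covering. From now on \emph{regular} means regular uniformly over all coverings. We call a map \emph{local} if it moves supports by a distance bounded in terms of $g_*$ and $\mathcal U$ alone.

\section{\textbf{Contribution of the Cells}}

\begin{proposition}\label{border}
There is $R_0$, depending only on $g_*$ and $\mathcal U$, with the following property. For every $\varepsilon>0$ there is $\rho_1\in(\rho/2,\rho)$ such that, for large $k$, a regular bordering of range $R_0$ and size at most $\varepsilon k$ exists.
\end{proposition}

\begin{proof}
We obtain size $C\varepsilon k$ with $C$ independent of $\varepsilon$. Take the towers of Lemma \ref{towers}. Choose $\rho_1$ so that the closed towers lie in the interior of $\cP(\rho_1)$. Choose $\delta<\min(\varepsilon,\rho/4)$ so that all towers avoid the closed disks of radius $\delta$ about the nodes. We remove these disks from the cells $\Omega$ and the arcs $e$, and we call their boundaries the \emph{circles}. Sums over cells, arcs and disks include all their lifts to $\tM$.

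\medskip
\noindent\textit{Step 1: Waves which do not propagate.}
In polar coordinates about an endpoint, an arc $e$ has a collar $\delta\le s\le\pi-\delta$, $|\vartheta|\le\rho/2$, with metric $ds^2+\sin^2s\,d\vartheta^2$. These collars are disjoint. With $dx=ds/\sin s$, a function $u$ vanishing on the circles has
\[
Q(u)=\int\big(\|\partial_\vartheta u\|^2+\langle Au,u\rangle\big)\,d\vartheta,\qquad A=-\partial_x^2-\lambda\sin^2s
\]
on the collar. Here $A$ acts on $L^2(dx)$ with Dirichlet conditions. Let $X_e$ be the spectral subspace where $A\le k$. By Weyl's law,
\begin{equation}\label{dimX}
\dim X_e=(\pi-2\delta)k/\pi+o(k)\le k .
\end{equation}
Let $H_\Omega\subset H^1(\Omega)$ consist of the functions $u$ which vanish on the circles and whose trace $u_e$ on each arc lies in $X_e$.

We decompose $w\in H^1(\tM)$ as
\begin{equation}\label{split}
w=w_0+w_1+w_2+w_3 .
\end{equation}
The term $w_0$ extends the Fourier modes $|m|\le4\delta k$ of the traces on the circles by a fixed radial cutoff. It has $O(\delta k)$ parameters for each circle.

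The term $w_1$ has two parts. For the modes $|m|>4\delta k$ we have $m^2-\lambda\sin^2s\ge m^2/2$ when $s\le2\delta$. We extend them as solutions of $Pz=0$ in $s<\delta$ and in $\delta<s<2\delta$, vanishing at $s=2\delta$. The normal derivative at $s=2\delta$ is $O(e^{-c|m|})$. What remains of $w$ now vanishes on the circles. If $f$ is the part of its trace on $e$ orthogonal to $X_e$, we put $\chi(\vartheta)e^{-|\vartheta|\sqrt A}f$ into $w_1$, where $\chi$ is a cutoff. Since $A\ge k$ on such $f$, the cutoff causes a negligible error in the equation.

Finally, $w_2$ lies in $H^1_0$ of the disks, and $w_3\in\bigoplus H_\Omega$ has no jump across the arcs. The four projections are tempered and local. The form $Q$ is positive, with tempered inverse, on each of the two kinds of functions in $w_1$. By Green's formula these two kinds, $w_2$ and $w_3$ are mutually $Q$-orthogonal up to negligible errors.

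A disk has $O(\delta k)$ Dirichlet eigenvalues within distance $1$ of $\lambda$. Indeed, only modes $|m|\le4\delta k$ can contribute. Two such eigenfunctions in one mode would have a combination with zero Cauchy data, contrary to (M3). So $Q$ is regular in $w_2$ after $O(\delta k)$ linear conditions are imposed for each disk.

\medskip
\noindent\textit{Step 2: Beams.}
Fix a tower. Quantize a cutoff supported in the projection of $U_0$ and equal to $1$ on most of it, and let $E$ be its complex spectral subspace for $[1/2,\infty)$. By Weyl's law we can arrange that
\begin{equation}\label{dimE}
\dim_\C E\ge(1-\varepsilon)|U_0|\,k/2\pi .
\end{equation}
For $f\in E$, (M4) gives a complex solution along the slightly prolonged tower. Localize it to the segment from $U_{j-1}$ to $U_j$, slightly prolonged, and restrict it to the cell $\Omega$ containing that segment. This gives $b_j(f)$ with $Pb_j(f)\equiv0$ on $\Omega$. Its Cauchy data on $\partial\Omega$ come only from $U_{j-1}$ and $U_j$. At $U_j$ they agree with those of $b_{j+1}(f)$.

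For a closed tower this also holds at $U_p=U_0$. Indeed $W(2\pi)=1$ on $\Sp^2$, so the solution closes up there and is a spherical harmonic up to a negligible error. Its real part belongs to $T_i$, up to such an error, by the choice of $\rho_1$. These real parts span a subspace $T_i^0\subset T_i$. By \eqref{dimT}, \eqref{dimE} and Lemma \ref{towers}(2), its codimension is at most $C\varepsilon k$.

On an arc write Cauchy data as $(d,n)=(u,\partial_\vartheta u)$. At a crossing the symbol of $A$ is at most $-ck^2$. Hence the data of a beam lie in $X_e\otimes\C$ up to negligible errors, and we may assume $\re b_j(f)\in H_\Omega$. Put $\kappa=\max(-A,1)^{1/2}$. The equation in the collar is $\partial_\vartheta^2u=Au$, so a complex beam has $n\equiv\pm i\kappa d$, the sign being the direction in which it crosses. We identify real data $(d,n)\in X_e\oplus X_e$ with
\[
z=\kappa^{1/2}d-i\kappa^{-1/2}n\in X_e\otimes\C .
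\]
Up to sign, $\omega(z,z')=\langle n,d'\rangle-\langle d,n'\rangle$ then equals $\im\langle z,z'\rangle$.

Let $z_j(f)$ be the data of the real part of the beam at $U_j$. It is $\kappa^{1/2}$ times the trace of the complex beam or its conjugate. So $z_j$ is complex linear or antilinear. Green's formula in the cell gives $|z_j(f)|^2\equiv|z_{j-1}(f)|^2$. The maps $z_j$ belonging to different disks over one arc have disjoint wave front sets, because the sets $\pm U_j$ are disjoint. We give $E$ the norm $|z_0(f)|$. After negligible changes, the $z_j$ are isometries with mutually orthogonal ranges.

\medskip
\noindent\textit{Step 3: Boundary conditions adapted to the beams.}
For each tower let $E_\R$ be the real span of an orthonormal basis of $E$. Fix angles $\beta_j$, one for each disk, distinct modulo $\pi$. Over an arc $e$, the sum of the spaces $z_j(e^{i\beta_j}E_\R)$ is the real span of an orthonormal system. Complete this system to an orthonormal basis of $X_e\otimes\C$, with real span $\ell_e$.

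Like every Lagrangian subspace, $\ell_e$ has a basis $e^{i\alpha_\nu}x_\nu$ with $x_\nu\in X_e$ orthonormal. There are $O(k)$ angles $\alpha_\nu$. So any fixed small interval about $0$ contains a number $\theta$ with $|\cos(\theta+\alpha_\nu)|\ge c/k$ for all $e$ and $\nu$. Then $e^{i\theta}\ell_e$ is the graph $n=R_ed$ of a tempered symmetric operator $R_e$. It contains $z_j(\ell_j)$, where $\ell_j=e^{i(\beta_j\pm\theta)}E_\R$. The spaces $\ell_j$ of one tower are uniformly transverse to each other.

Put $y(z)=n-R_ed$. Then
\begin{equation}\label{pairing}
\langle y(z),d(z')\rangle=\omega(z,z')\qquad\text{if }y(z')=0 .
\end{equation}
Let $Y_e\subset X_e$ be the image under $y$ of the sum of the spaces $z_j(i\ell_j)$ for the inner disks over $e$. Taking $z'=iz$ in \eqref{pairing} shows that this parametrization of $Y_e$ has a tempered inverse. By \eqref{dimX}, \eqref{dimE} and Lemma \ref{towers}(1),
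\begin{equation}\label{codim}
\dim X_e-\dim Y_e\le C\varepsilon k .
\end{equation}

Let $\sigma_{\Omega e}=1$ if $\partial_\vartheta$ points out of $\Omega$ along $e$, and $\sigma_{\Omega e}=-1$ otherwise. On $H_\Omega$ define
\[
q_\Omega(u)=\int_\Omega(|du|^2-\lambda u^2)\,dv-\sum_{e\subset\partial\Omega}\sigma_{\Omega e}\langle R_eu_e,u_e\rangle,
\]
and put $q=\sum q_\Omega$. For $u\in\bigoplus H_\Omega$ let $[u]_e=\sum_\Omega\sigma_{\Omega e}(u|_\Omega)_e$ be the jump. If $[u]=0$ then $q(u)=Q(u)$. For a sum $b$ of real beams in $\Omega$, Green's formula gives
\begin{equation}\label{green}
q_\Omega(b,u)\equiv\sum_e\sigma_{\Omega e}\langle y_e(b),u_e\rangle ,
\end{equation}
where $y_e(b)$ is $y$ applied to the data of $b$ on $e$.

\medskip
\noindent\textit{Step 4: Separating the towers from the cells.}
Consider
\[
\mathcal Q(u,y)=q(u)-2\langle y,[u]\rangle,\qquad u\in\bigoplus H_\Omega,\quad y\in\bigoplus Y_e .
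\]
The vector $y$ corresponds to elements $f_j\in i\ell_j$, one for each lifted inner disk. Put $f_j=0$ at the ends of open towers. For each segment let $h_j\in E$ be the unique vector with $h_j-f_{j-1}\in\ell_{j-1}$ and $h_j-f_j\in\ell_j$, and put $b(y)=\sum\re b_j(h_j)$. On both sides of each arc we have $y_e(b(y))\equiv y_e$. Hence \eqref{green} gives
\begin{equation}\label{diag}
\mathcal Q(u'+b(y),y)\equiv q(u')-q(b(y)).
\end{equation}

The Cauchy data of $b(y')$ jump at $U_j$ by $\pm z_j(h'_j-h'_{j+1})$, a missing vector at an end being read as $0$. Here $h'_j-h'_{j+1}\in\ell_j$. By \eqref{green}, \eqref{pairing} and orthogonality,
\[
q(b(y),b(y'))\equiv\sum_{\text{lifted towers}}\ \sum_{j\text{ inner}}\pm\im\langle f_j,h'_j-h'_{j+1}\rangle .
\]
The contribution of a tower is the tensor product of the identity of $E_\R$ with a matrix of fixed size, depending continuously on $\theta$. Its kernel consists of those $y'$ for which $h_j'$ is independent of $j$.

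For an open tower this constant lies in $\ell_0\cap\ell_p=0$. For a closed tower it is arbitrary, and $b(y')$ is the corresponding element of $T_i^0$. Here we use that closed towers are contractible, and so remain closed in $\tM$. In each case the rank does not depend on $\theta$, so the nonzero eigenvalues stay away from zero. Thus $q(b(y))$ is regular modulo a subspace which $b$ identifies with the closed span $T^0$ of the lifts of the $T_i^0$.

\medskip
\noindent\textit{Step 5: The cells.}
We claim that
\begin{equation}\label{cell}
\|u\|_{H^1}\le k^C\|q_\Omega(u,\cdot)\|
\end{equation}
on a subspace of $H_\Omega$ of codimension at most $C\varepsilon k$. First require $u_e\in Y_e$ for all $e$; this is permitted by \eqref{codim}. Testing against $b(y)|_\Omega$ in \eqref{green} then bounds the traces of $u$ by the right side of \eqref{cell}, up to a negligible multiple of $\|u\|$. Subtract a tempered linear extension of these traces to get $u_0\in H_0^1(\Omega)$, and extend $u_0$ by zero. By Step 1,
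\[
Q(u_0,w)\equiv Q(u_0,w_0)+q_\Omega(u_0,w_3)\qquad\text{for all }w\in H^1 .
\]
The first term vanishes after $O(\delta k)$ further linear conditions on $u$. Now (M3) bounds $u_0$, and \eqref{cell} follows.

Consider the bounded operator which represents $q_\Omega$ on $H_\Omega$. By \eqref{cell}, its spectral subspace for $[-k^{-C}/2,k^{-C}/2]$ has dimension at most $C\varepsilon k$. So $q_\Omega$ is regular after at most $C\varepsilon k$ linear conditions are imposed.

\medskip
\noindent\textit{Step 6: The bordering.}
Choose a tempered local map $\iota:\bigoplus X_e\to\bigoplus H_\Omega$ with $[\iota x]=x$. For $w\in H^1(\tM)$ and $x\in\bigoplus X_e$ put $u=w_3+\iota x$ and $u'=u-b(y)$. Consider
\begin{equation}\label{total}
Q(w)+2q(w_3,\iota x)+q(\iota x)-2\langle y,x\rangle=Q(w)-Q(w_3)+\mathcal Q(u,y).
\end{equation}
Add multipliers which impose $w_0=0$, the conditions of Step 1 on $w_2$, and those of Step 5 on $u'$. Use $(w_0,w_1,w_2,u',y)$ as coordinates. By Step 1 and \eqref{diag}, the resulting form is regular modulo the subspace found in Step 4. On that subspace $w$ ranges over $T^0$. Therefore its restriction to $w\perp T^0$ is regular.

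Write $x=x'+x''$ with $x'\in\bigoplus Y_e$ and $x''$ orthogonal to that space. The block in the variables $(x',y)$ and its inverse have the form
\[
\begin{pmatrix}S&-1\\-1&0\end{pmatrix},\qquad\begin{pmatrix}0&-1\\-1&-S\end{pmatrix},
\]
with $S$ local. We take the Schur complement of this block. It is regular and local. The term $Q(w)$ is unchanged, because $w$ is not coupled to $y$.

Finally write $w$ as the sum of an element of $\cH$ and an element of $T\ominus T^0$. The auxiliary variables are now this last component, $x''$, and the multipliers. There are at most $C\varepsilon k$ of them for each band, arc, disk or cell. Assign each to an adjacent site, and equalize the sizes by adding uncoupled variables with $D=1$. This is the required bordering.
\end{proof}

\section{\textbf{Non-membership of the Spectrum}}

\begin{theorem}\label{potential}
Let the metric belong to $\mathcal M(\rho)$, and let $N$ be given. For all large $k$ there is a smooth function $V$ on $M$, vanishing near $G$, such that $\|V\|_{C^N}\le k^{-N}$ and the form $Q(w)+\int Vw^2\,dv$ is regular on $H^1(\tM)$.
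\end{theorem}

\begin{proof}
Put $\tau=\rho^2/100$. Take the bordering of Proposition \ref{border}, with $\varepsilon$ to be chosen, and fix $\rho_2\in(\rho_1,\rho)$. A tempered function is \emph{admissible} for $C_i$, or for a site above it, if it is a sum of a bounded number of terms of the following two types.
\begin{itemize}
\item[(a)] An element of $T_i(\rho_2)\ominus T_i$.
\item[(b)] A compactly microlocalized function $f$ supported in an open ball $B$ of radius $\rho/10$ centered on $C_i$. The orbits through $\WF f\cap S^*M$ must avoid $\cP(\rho_1)$. When $B$ is placed in $\Sp^2$, the corresponding great circles must meet $\{|t|\le\tau\}$ only in $B\cup(-B)$.
\end{itemize}
Admissible functions are orthogonal to $T$ up to negligible errors.

\medskip
\noindent\textit{Step 1: Moving the sources to the bands.}
Subtracting the projection of $Fc$ onto $T$ does not change the bordering, so we assume $Fc\perp T$. Up to negligible errors this projection is local. Let $v:\ell^2\to H^1$ be tempered and local, and let $v'$ be its projection to $\cH$. Since $P\psi\equiv0$ on $T$,
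\begin{multline}\label{shift}
\fB(u+v'c,c)\equiv Q(u)+2\langle(F+Pv)c,u\rangle\\
+\langle Dc,c\rangle+Q(vc)+2\langle Fc,vc\rangle .
\end{multline}
So we may change $F$ by $Pv$ at the cost of a local change in $D$. By (M1) we may assume that $\WF(Fc)$ is close to $S^*M$.

Use a microlocal partition of unity. For each nearby site, split off a piece $f$ which agrees with $Fc$ near $\cP_i(\rho_1)$ and whose wave front set lies over the interior of $\cP_i(\rho_2)$. Then $f\perp T_i$ up to a negligible error. By (M2), $f$ differs by a term $Pv$ from the average of $W(t)f$ over $0\le t\le2\pi n_i$. This average is $1/n_i$ times the pullback of $\Pi\bar f$, where $\bar f$ is the pushforward of $f$ to $\Sp^2$. So it is of type (a).

The wave front set of the remainder avoids $\cP(\rho_1)$. Cut it into small pieces. By (M2), move each piece for a time at most $L$ to a point where its orbit crosses some $C_i$, and take real parts. The angle of crossing exceeds $\rho_1>\rho/2$. By the choice of $\tau$, a sufficiently small piece becomes a term of type (b). Thus $Fc$ is a sum of functions admissible for sites at bounded distance. The number of pieces may depend on $\varepsilon$, but this distance and the range of $D$ do not.

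\medskip
\noindent\textit{Step 2: Reduction to adjacent sites.}
Two sites are adjacent if they share a vertex. For each site of the universal covering choose, equivariantly, a finite tree of adjacent sites rooted there. It should contain all sites at which the variable $c$ of the root is used by $F$ or $D$. At each other site of the tree introduce a copy of $c$, and a multiplier forcing that copy to equal the one at the preceding site. This preserves regularity.

We may now attach each admissible part of $Fc$ to the copy at its own site, and write each term of $D$ using copies at one site. We obtain a regular bordering, still called $\fB$, with two new properties. The $a$-th variable at a site is sent by $F$ to a function $f_a$ admissible for that site. The operator $D$ consists of blocks at single sites and blocks at vertices.

The new size is at most $C\varepsilon k$, with $C$ independent of $\varepsilon$. By \eqref{dimT} we can choose $\varepsilon$ so that it is less than $\dim T_i(\tau)$. We identify the variables with the coefficients of functions $\psi_a\in T_i(\tau)$ which come from orthonormal harmonics. Their lifts span a subspace $T'\subset T$.

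\medskip
\noindent\textit{Step 3: Producing the sources.}
We claim that there is a tempered $V_1$, with negligible matrix, such that
\begin{equation}\label{source}
V_1\psi_a\equiv f_a+Pv_a ,
\end{equation}
where $v_a$ is tempered and supported in the band of $\psi_a$. By linearity we may treat one band $B_i$ and one term of the $f_a$ at a time, with $f_a=0$ for the other bands. We use Lemma \ref{sphere}(2) with $\mathcal A$ corresponding to $\cP_i(\tau)$ and with $S=\sum(\psi_a\otimes\phi_a+\phi_a\otimes\psi_a)$.

For type (a) take $\phi_a=f_a$, so that $\mathcal B$ consists of the orbits with inclination in $[\rho_1,\rho_2]$. The function $V_S$ is negligible for $|t|\ge2\tau$. Let $V_1$ be its pullback to $B_i$, cut off. Its form on $T_i$ is negligible, because $\phi_a\perp T_i$. We have $\Pi(V_S\psi_a-\phi_a)=0$, and the wave front set of $V_S\psi_a-\phi_a$ meets $S^*\Sp^2$ only in $\mathcal B$. The first part of Lemma \ref{sphere}(3) gives \eqref{source} on $B_i$.

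For type (b) place $B$ in $\Sp^2$ and take $\phi_a=\Pi f_a$. Now $\mathcal B$ consists of the orbits through $\WF f_a\cap S^*\Sp^2$, and $V_S$ is negligible outside a compact subset of $B\cup(-B)$. Let $V_1$ be $2V_S$, cut off to $B$. Since $V_S$ is even,
\[
\Pi(V_1\psi_a)\equiv\Pi(V_S\psi_a)\equiv\Pi f_a .
\]
The second part of Lemma \ref{sphere}(3) gives \eqref{source} on $B_i$. For any $\psi\in T_i$, the set $\WF(V_1\psi)\cap S^*M$ lies in $\mathcal B$, which misses $\cP(\rho_1)$. So the form of $V_1$ on $T_i$ is negligible.

In both cases, if $\psi\in T_j$ with $j\ne i$, then $\WF\psi$ misses $\mathcal A\cup\mathcal B$ over the support of $V_1$. Hence $\WF(V_1\psi)$ misses $S^*M$. The remaining entries of the matrix are therefore negligible, and (M1) gives \eqref{source} on $B_j$. This proves the claim.

\medskip
\noindent\textit{Step 4: Rescaling.}
For a second function $V_2$ consider the form
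\[
\fB_1(u,\psi)=Q(u)+2\langle V_1\psi,u\rangle+\langle V_2\psi,\psi\rangle,\qquad u\in\cH,\quad\psi\in T .
\]
With $v$ as in \eqref{source}, the form $\langle Dc,c\rangle+Q(vc)+2\langle Fc,vc\rangle$ consists of blocks at sites and at vertices. By Lemma \ref{program} we can choose $V_2$ whose matrix is this form on $T'$, is $k^{A_0}$ times the identity on the complement of $T'$ in each $T_i$, and has no other entries. By \eqref{shift} and \eqref{source}, $\fB_1$ is regular on $\cH\oplus T'$. For $A_0$ large, eliminating the remaining block changes this form by $O(k^{C-A_0})$. So $\fB_1$ is regular, and we fix such an $A_0$.

Let $\zeta$ be a tempered cutoff, $0\le\zeta\le1$, vanishing near $G$ and equal to $1$ at distance at least $k^{-A}$ from $G$. Multiplying $V_1$ and $V_2$ by $\zeta$ changes $\fB_1$ and the matrices by $O(k^{C-A/2})$, with $C$ independent of $A$. Multiplying the right inverse of Lemma \ref{program} by $\zeta$ causes an error of the same order. For large $A$, a Neumann series therefore gives a tempered $V_3$, with $\|V_3\|_\infty\le k^{C-A/2}$, such that the matrix of $\zeta(V_1+V_3)$ is exactly zero. Replace $V_1$ by $\zeta(V_1+V_3)$ and $V_2$ by $\zeta V_2$. If $A$ is large, $\fB_1$ remains regular.

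Now put $s=k^{-N'}$ and $V=sV_1+s^2V_2$. Every $w\in H^1(\tM)$ can be written $w=u+s^{-1}\psi$ with $u\in\cH$ and $\psi\in T$. Since $P\psi\equiv0$ and $\langle V_1\psi,\psi\rangle=0$,
\[
Q(w)+\int Vw^2\,dv\equiv\fB_1(u,\psi)+2s\langle V_2\psi,u\rangle+\langle Vu,u\rangle .
\]
The last two terms have norm $O(sk^C)$, and $\fB_1$, $V_1$, $V_2$ do not depend on $N'$. So for $N'$ large the form is regular and $\|V\|_{C^N}\le k^{-N}$.
\end{proof}

\section{\textbf{Walls in Higher Dimensions}}

Let $M$ be a closed manifold. Fix finitely many coordinate balls $O_i$, and compact sets $K_i\subset O_i$ which cover $M$.

\begin{lemma}\label{walls}
Every smooth metric can be approximated in $C^\alpha$, $\alpha<1$, by smooth metrics with the following property. There are smooth domains $K_i\subset\Omega_i\Subset O_i$ such that, with $t_i$ the signed distance to $\partial\Omega_i$, the metric is a product on a collar $|t_i|\le r$. Moreover $\langle dt_i,dt_j\rangle=0$ where two collars meet.
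\end{lemma}

\begin{proof}
Let $\zeta(t)$ vanish near $0$ and equal $t$ for $|t|\ge\eta$, with $0\le\zeta'\le2$. Suppose the $\Omega_j$ have been found for $j<i$. The fields $\nabla t_j$ are parallel and orthogonal, so their flows commute. Take a function equal to $1$ on $K_i$ and supported in $O_i$, and compose it with all the maps $(t_j,x)\mapsto(\zeta(t_j),x)$. For small $\eta$ the result $f$ is uniformly close to the original function. It is independent of $t_j$ near $\partial\Omega_j$ for each $j<i$. Put $\Omega_i=\{f>c\}$ for a regular value $c$ near $1/2$.

In Fermi coordinates about $\partial\Omega_i$, replace $dt^2+g_t$ by $dt^2+g_{\zeta(t)}$, with a new, much smaller $\eta$. This change is $O(\eta)$ in $C^0$ and bounded in $C^1$, hence small in $C^\alpha$. Near $\partial\Omega_j$ both the old metric and $\Omega_i$ split off the variable $t_j$, and so does the new metric. We decrease $r$ and continue.
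\end{proof}

\begin{proposition}\label{bragg}
Fix a metric as in Lemma \ref{walls} and $0<\beta<1/2$. For large $k$ there are $\lambda\in[k^2,k^2+1]$ and a smooth $V$, with $|V|+k^{-1}|dV|\le Ck^{2-\beta}$, such that $\Delta+V-\lambda$ is invertible on every covering, with a uniform bound.
\end{proposition}

\begin{proof}
Put $a=k^{2-\beta}$. The first gap of the Mathieu operator $-\partial_t^2+4a\cos2\omega t$ has endpoints $\omega^2\pm2a+O(a^2/\omega^2)$ \cite{MW}. So it contains $[\omega^2-a,\omega^2+a]$ when $\omega^2\ge p_0a$, for a fixed integer $p_0$. Consider these potentials with $\omega^2=pa$ for the integers $p_0\le p\le3k^\beta$, together with the constant potential $p_0a$. Each $E\le2k^2$ is at distance at least $a/2$ from the spectrum of one of the resulting operators.

Choose $V_0\in C_c^\infty(-r,r)$ which agrees with these potentials on disjoint intervals of length $\ell\asymp k^{-\beta}$, with $|V_0|+k^{-1}|V_0'|\le Ca$. Given $E\le2k^2$, let $I_E$ be the interval of the potential just selected, and put $L_E=-\partial_t^2+V_0-E$. For $\chi\in C_c^\infty(I_E)$ we have $\|\chi y\|\le(2/a)\|L_E(\chi y)\|$. Caccioppoli's inequality bounds $\|y'\|$ by $C(k\|y\|+k^{-1}\|L_Ey\|)$, taken on a slightly larger interval. Hence
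\[
\|y\|_{L^2(J)}\le Ck^{2\beta-1}\|y\|_{L^2(J')}+C\|L_Ey\|
\]
for intervals $J\subset J'\subset I_E$ whose endpoints are a fixed fraction of $\ell$ apart. Since $2\beta<1$, we can iterate this a fixed number of times to gain any power of $k$. If $\chi_E$ rises from $0$ to $1$ in the middle third of $I_E$, we get
\begin{equation}\label{cut}
\|L_E(\chi_Ey)\|\le k^{-n-1}\|y\|+k^2\|L_Ey\|\qquad\text{in }L^2(-r,r).
\end{equation}

Put $V=\sum V_0(t_i)$ and $H=\Delta+V$. We take $t_i>0$ inside $\Omega_i$, and $r$ so small that the $i$-th collar lies in $O_i\setminus K_i$. On $M$ the operator $H$ has $O(k^n)$ eigenvalues below $2k^2$. Choose $\lambda\in[k^2,k^2+1]$ at distance at least $ck^{-n}$ from them.

On the $i$-th collar $H=-\partial_t^2+V_0+A_i$, where $A_i\ge-Ca$ acts on $\partial\Omega_i$. Given $u\in C^\infty(O_i)$, expand it on the collar in eigenfunctions of $A_i$, and multiply the component with eigenvalue $\nu$ by $\chi_{\lambda-\nu}(t_i)$. Extend the result by $u$ on the inner side and by $0$ on the outer side. This is a function on $M$ equal to $u$ on $K_i$. By \eqref{cut},
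\[
ck^{-n}\|u\|_{L^2(K_i)}\le Ck^{-n-1}\|u\|_{L^2(O_i)}+Ck^2\|(H-\lambda)u\|_{L^2(O_i)} .
\]
For $u\in C_c^\infty(\tM)$, square this and sum over all lifts of all the $O_i$. The first term on the right is absorbed, and the proposition follows.
\end{proof}

\section{\textbf{Bubbles on Complete Manifolds}}

Let $(M,g_0)$, $a$ and $b$ be as in Theorem \ref{prescribe}. After scaling, $g_0$ has injectivity radius at least $10$ and sectional curvature at most $1/100$ in absolute value. Take a maximal set of points $p_j$ at mutual distance at least $2$. Let $r_j$ be the distance to $p_j$, and in this section put $B_j=\{r_j<1\}$. Fix a cutoff $0\le\chi\le1$, equal to $1$ on $[0,1/2]$ and supported in $[0,1)$. For numbers $s_j\in[\sigma,1]$ and $\gamma>0$ consider
\begin{equation}\label{bubble}
g=\gamma\,u^2g_0,\qquad u=1+\sum_j\frac{\chi(r_j)}{s_j^2+r_j^2}.
\end{equation}
For fixed $\sigma>0$, the function $u$, its gradient and its Hessian are bounded, by Hessian comparison. So $g$ is uniformly equivalent to $g_0$ and has bounded curvature. Its unit balls have volume bounded below, so its injectivity radius is positive \cite{CGT}. Let $\bar g$ be the metric with all $s_i=\sigma$, and let $g_{j,s}$ be obtained from it by changing $s_j$ to $s$.

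\begin{proposition}\label{defect}
We can choose $\sigma$ and $\gamma$ so that the following hold for $\lambda\in[a,b]$. For $\bar g$, the forms $Q_\lambda$ are uniformly invertible. For each $j$ and $\mu\in[a,b]$ there is $s$ such that $\mu$ is an eigenvalue of $g_{j,s}$ and, for this metric, $\|Q_\lambda^{-1}\|\le C/|\lambda-\mu|$. The constant is independent of $j$ and $\mu$.
\end{proposition}

\begin{proof}
First let $\gamma=1$. The ball $(B_j,s_j^2g)$ is uniformly bi-Lipschitz to a cap in the unit sphere which contains a hemisphere. Such caps have a uniform Poincar\'e inequality, as one sees by extending functions by inversion in the boundary. So if $f$ has mean zero on $(B_j,g)$, then
\[
\int_{B_j}f^2\,dv\le C\sigma^{-2}\int_{B_j}|df|^2\,dv .
\]
The balls $\{r_i<7\}$ have bounded overlap, and they cover $M$ even if one is omitted. For $g_0$, the $L^2$ norm of $f$ on such a ball is controlled by that of $df$ there and that of $f$ on $B_i$. Both $g_0$-integrals are at most the corresponding $g$-integrals. Therefore
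\begin{equation}\label{plus}
\int_M|df|^2\,dv\ge c\sigma^2\int_Mf^2\,dv
\end{equation}
if $f$ has mean zero on every $B_i$. One ball with $s_j=1$ may be exempted, since $u\le2$ on it.

Put $\phi_j=\chi(r_j)$ if $n\ge3$. If $n=2$, let $\phi_j$ be the logarithmic cutoff between $r_j=\sigma$ and $r_j=1$. When $s_j=\sigma$ we have $\int\phi_j^2\,dv\ge c\sigma^{-n}$. The Rayleigh quotient of $\phi_j$ is then $O(\sigma^n)$ for $n\ge3$ and $O(\sigma^2/|\log\sigma|)$ for $n=2$. In both cases it is $o(\sigma^2)$. We fix $\sigma$ and $\gamma$ so that these quotients are at most $a/2$ and the constant in \eqref{plus} becomes at least $2b$.

A form which is uniformly negative on $W_-$ and uniformly positive on $W_+$ is invertible on $W_-\oplus W_+$: as in \cite{ST}, test $f_-+f_+$ against $f_+-f_-$. Let $W_+$ be the space of functions with mean zero on every $B_i$. Taking for $W_-$ the closed span of all the $\phi_i$ proves the assertion about $\bar g$.

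For $g_{j,s}$ omit $\phi_j$ from $W_-$. Then $Q_\lambda$ is uniformly invertible on $W=W_-\oplus W_+$, which has codimension one. Let $\psi\in\phi_j+W$ be $Q_\lambda$-orthogonal to $W$. The Schur complement $\Phi(\lambda,s)=Q_\lambda(\psi)$ is continuous, and
\[
\min_{f\in W_+}Q_\lambda(\phi_j+f)\le\Phi(\lambda,s)\le\max_{f\in W_-}Q_\lambda(\phi_j+f).
\]
The right side is negative for $s=\sigma$, and the left side is positive for $s=1$. So $\Phi(\mu,s)=0$ for some $s$, and $\mu$ is then an eigenvalue. Moreover $\partial_\lambda\Phi=-\|\psi\|_{L^2}^2\le-c$, because $\psi$ and $\phi_j$ have the same mean on $B_j$. Hence $|\Phi(\lambda,s)|\ge c|\lambda-\mu|$, which gives the bound.
\end{proof}

\section{\textbf{Proof of Main Theorems}}

\begin{proof}(\textbf{Theorem \ref{surface}})
Let $\mathcal U_l$ be the set of $\varphi\in\mathcal U$ for which $e^{2\varphi}g_*$ has a common gap point greater than $l$. It is open. Let $g\in\mathcal M(\rho)$ and take $V$ from Theorem \ref{potential}. The Dirichlet integral is conformally invariant, so the form $Q_\lambda$ of the metric $(1-V/\lambda)g$ is $Q(w)+\int Vw^2\,dv$. Thus $\lambda=k(k+1)$ is a common gap point of this metric. Since $V$ vanishes near $G$ and is as small as we wish in any $C^N$, Lemma \ref{generic} shows that $\mathcal U_l$ is dense. By Baire's theorem $\bigcap_l\mathcal U_l$ is nonempty, and Lemma \ref{unbounded} applies.
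\end{proof}

\begin{proof}(\textbf{Corollary \ref{cor}})
Apply the theorem to the torus. By Moser's theorem a diffeomorphism makes the area form a constant multiple of the standard one. Then $\Delta=-\operatorname{div}(g^{-1}\nabla)$, which gives (1). By uniformization the lifted metric is also isometric to $\epsilon|dx|^2$ with $\epsilon$ periodic under a lattice, which gives (2). For (3) take the universal covering of a surface of genus two. It is uniformly equivalent to the hyperbolic plane, so the bottom of its spectrum is positive. In each case the common gap points lie outside the whole spectrum.
\end{proof}

\begin{proof}(\textbf{Theorem \ref{holder}})
(1) The space $\mathcal R(M)$ is open in a Fr\'echet space, and smooth metrics are dense in it. By Baire's theorem and Lemma \ref{unbounded}, it suffices to approximate a metric $g$ from Lemma \ref{walls} in $C^\alpha$, $\alpha<1/2$, by smooth metrics with a large common gap point. Take $\alpha<\beta<1/2$, and take $V,\lambda$ from Proposition \ref{bragg}. For $n=2$ use $(1-V/\lambda)g$.

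For $n\ge3$ put $p=(n+2)/(n-2)$ and solve
\[
\Delta\phi+\lambda\phi^p=(\lambda-V)\phi .
\]
The constants $(1\pm\|V\|_\infty/\lambda)^{1/(p-1)}$ are a supersolution and a subsolution. So there is a smooth solution with $|\phi-1|\le Ck^{-\beta}$. Then $|\Delta\phi|\le Ck^{2-\beta}$, and the gradient estimate on balls of radius $1/k$ gives $|d\phi|\le Ck^{1-\beta}$. Hence $\|\phi-1\|_{C^\alpha}\le Ck^{\alpha-\beta}$. The metric $g'=\phi^{p-1}g$ satisfies
\[
(\Delta_{g'}-\lambda)u=\phi^{-p}(\Delta+V-\lambda)(\phi u),
\]
so $\lambda$ is a common gap point of $g'$.

(2) Put $d=n-1$, and let $A\in SL(d,\Z)$ be the square of the companion matrix of $x^d-3x-1$. It has no eigenvalue of modulus one. Being the square of a real invertible matrix, it equals $e^B$ with $B$ real, and $B$ has trace zero. Let $w>0$ be the periodic ground state of $-\partial_z^2+\cos2\pi z$, with eigenvalue $E_0$. The analytic metric
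\[
dz^2+w(z)^{4/d}\,|e^{zB}dx|^2\qquad\text{on }\R\times(\R^d/\Z^d)
\]
is invariant under $(z,x)\mapsto(z+1,A^{-1}x)$, with compact quotient. On the Fourier mode $\xi\in\Z^d$ its Laplacian is unitarily equivalent to
\[
-\partial_z^2+\cos2\pi z-E_0+4\pi^2w^{-4/d}|e^{-zB^T}\xi|^2 .
\]
For $\xi=0$ this is a Mathieu operator, all of whose gaps are open by Ince's theorem \cite{MW}. For $\xi\ne0$ the integer vectors $(A^T)^j\xi$ are distinct. So the potential tends to infinity with $|z|$, and the spectrum is discrete. It depends only on the orbit of $\xi$. It can meet $[0,E]$ only if that orbit contains a vector of length at most $C\sqrt{E+1}$. Hence the nonzero modes together add a locally finite set to the spectrum, and there are gaps tending to infinity.
\end{proof}

\begin{proof}(\textbf{Theorem \ref{prescribe}})
If $K$ is empty, take $\bar g$. Otherwise choose a sequence $\mu_\nu\in K$ having every point of $K$ as a limit point. Choose indices $j_\nu$ and radii $R_\nu\to\infty$, $R_\nu\ge1$, such that the balls $\{r_{j_\nu}<3R_\nu\}$ are disjoint. Define $g$ by \eqref{bubble}, with $s_{j_\nu}$ given by Proposition \ref{defect} for $\mu_\nu$, and all other $s_j$ equal to $\sigma$. Let $g_\nu$ be the metric in which only $s_{j_\nu}$ is changed.

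Choose Lipschitz functions with $\chi_0^2+\sum_{\nu\geq1}\chi_\nu^2=1$ as follows. The function $\chi_\nu$ equals $1$ for $r_{j_\nu}\le R_\nu$ and $0$ for $r_{j_\nu}\ge2R_\nu$. Between these radii $d\chi_\nu$ and $d\chi_0$ are $O(1/R_\nu)$. We use the identity
\begin{equation}\label{comm}
Q_\lambda(f,\chi w)-Q_\lambda(\chi f,w)=\int\langle w\,df-f\,dw,d\chi\rangle\,dv .
\end{equation}

Let $\lambda\in[a,b]\setminus K$. Resetting finitely many $s_{j_\nu}$ to $\sigma$ does not change $\ess$, so we may assume that all $R_\nu$ exceed a large number $R$. The forms $Q_\lambda$ of $\bar g$ and of the $g_\nu$ are uniformly invertible. So for $f\in H^1$ and each $\nu\ge0$ there is $w_\nu$ with
\[
Q_\lambda(\chi_\nu f,w_\nu)\ge\|\chi_\nu f\|_{H^1}^2,\qquad\|w_\nu\|_{H^1}\le C\|\chi_\nu f\|_{H^1}.
\]
By \eqref{comm}, $Q_\lambda(f,\sum\chi_\nu w_\nu)\ge(1-C/R)\|f\|_{H^1}^2$. Hence $Q_\lambda$ is invertible, and $\lambda\notin\ess$.

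Conversely, let $\psi_\nu$ be the eigenfunction of $g_\nu$ for $\mu_\nu$, normalized in $H^1$. By \eqref{comm}, the functional $Q_{\mu_\nu}((1-\chi_\nu)\psi_\nu,\cdot)$ has norm $O(1/R_\nu)$. On the support of $1-\chi_\nu$ we have $g_\nu=\bar g$, so $\|(1-\chi_\nu)\psi_\nu\|_{H^1}=O(1/R_\nu)$. Thus the functions $\chi_\nu\psi_\nu$ have disjoint supports and norms tending to $1$, and for the metric $g$ they satisfy $Q_{\mu_\nu}(\chi_\nu\psi_\nu,\cdot)\to0$. It follows that $Q_\lambda$ is not Fredholm at any limit point $\lambda$ of the $\mu_\nu$. Therefore $K\subset\ess$.
\end{proof}

\end{document}
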